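\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage{enumerate}

\newcommand{\defn}[1]{{\em #1}}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator\ind{ind}
\DeclareMathOperator\CZ{CZ}
\DeclareMathOperator\slk{sl}
\DeclareMathOperator\Int{int}
\def\bR{\mathbb{R}}
\def\bC{\mathbb{C}}
\def\bZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\hX{\widehat X}
\def\AH{A_{\rm Hopf}}
\def\cGH{c_1^{\rm GH}}
\def\cSH{c_{\rm SH}}
\def\cECH{c_1^{\rm ECH}}
\def\cst{c_Z^{\rm st}}
\newcommand{\case}[1]{\vspace{.1in}\noindent{\em Case #1\/}}
\newcommand{\step}[1]{\vspace{.1in}\noindent{\em Step #1\/}}
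\newcommand{\topic}[1]{\vspace{.1in}\noindent{\bf #1}}

\begin{document}
\title{The first ECH capacity of a dynamically convex domain is its displacement energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The first ECH capacity of a dynamically convex domain in $\bR^4$ is known to equal its cylindrical capacity and the least action of a Hopf orbit. We prove that this number is also the first Gutt--Hutchings capacity, the symplectic homology capacity, the displacement energy and the stabilized cylindrical capacity. The main step shows that a genus zero holomorphic curve of least action is an embedded plane. To rule out a double point, we smooth it and study the discriminant of the resulting elliptic curves.
\end{abstract}

\tableofcontents

\section{Introduction}\label{section:intro}

Embedded contact homology (ECH) and symplectic homology both assign capacities to a star-shaped domain $X\subset\bR^4$ \cite{qech,gh}. The first theory is built from embedded holomorphic curves of any genus, and the second from genus zero curves which may have double points. The goal of this paper is to show that the first capacities of the two theories agree whenever $X$ is dynamically convex.

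For toric $X$, Choi \cite{choi} described the ECH chain complex in terms of lattice paths, and Gutt, Hutchings and Ramos \cite{ghr} proved that all normalized capacities agree on dynamically convex toric domains. (For circle symmetry, see \cite{mrv}.) Without symmetry, the Gromov width can be smaller than the other capacities even for convex $X$ \cite{hko}. However, Abbondandolo, Edtmair and Kang \cite{aek} proved that the cylindrical capacity of a convex domain is the least action of a Reeb orbit. By \cite{ak,irie}, this is also its symplectic homology capacity. These results use convexity itself, which is not a symplectic invariant. The invariant substitute is the dynamical convexity of Hofer, Wysocki and Zehnder \cite{hwz}, which defines a strictly larger class even up to symplectomorphism \cite{ce}.

For every dynamically convex $X$, Hryniewicz, Hutchings and Ramos \cite{hhr} and Edtmair \cite{edtmair} showed that
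\begin{equation}\label{eq:known}
\cECH(X)=c_Z(X)=\AH(X).
\end{equation}
On the side of symplectic homology, every star-shaped $X$ satisfies
\begin{equation}\label{eq:chain}
\cGH(X)\le\cSH(X)\le e(X)\le c_Z(X),
\end{equation}
see \cite{ghr,hermann,gs}. To our knowledge, equality in \eqref{eq:chain} was known only under an assumption of convexity or symmetry. We remove both.

\begin{thm}\label{thm:capacities}
If $X\subset\bR^4$ is a dynamically convex star-shaped domain, then
\[ \cGH(X)=\cSH(X)=e(X)=\cst(X)=c_Z(X)=\cECH(X)=\AH(X). \]
\end{thm}

In particular, if $X$ can be displaced with energy less than $r$, then $X$ embeds in the cylinder of area $r$. Also, $X\times\bR^{2N}$ embeds in no thinner cylinder than $X$ does. Theorem \ref{thm:capacities} is deduced in \S\ref{section:capacities} from our main theorem, which concerns curves in the completion $\hX$.

\begin{thm}\label{thm:main}
Let $X\subset\bR^4$ be a non-degenerate star-shaped domain whose Reeb orbits of action at most $L$ all have $\CZ\ge3$, and let $J$ be a generic admissible almost complex structure on $\hX$. Suppose there is a genus zero $J$-holomorphic curve of action at most $L$. Then the least action of such a curve is attained by an embedded plane asymptotic to a Hopf orbit with $\CZ=3$.
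\end{thm}

Two pictures may help in reading the proof.
\begin{enumerate}[(a)]
\item The plane cubics $y^2=x^3+ax+b$ through a general point of $\bC^2$ have a trefoil as their link at infinity, and three of them are nodal. Their discriminant is a non-constant polynomial in $a$, so the family cannot be compact. Indeed, as $a\to\infty$ the cubics converge to a line, whose link is unknotted.
\item A plane with a double point can be smoothed to a genus one curve. If the plane has least action, the genus one curves through a point form a closed surface. A Reeb orbit singles out a tangent direction at the puncture, so the discriminant is a complex-valued function on this surface. All its zeros are positive, which is impossible.
\end{enumerate}

The closed counterpart of Theorem \ref{thm:main} is McDuff's theorem on immersed spheres \cite{immersed}, and we borrow from it the strategy of degenerating a curve of least area. The fact behind (b) is the classical relation $12\psi=\delta_{\rm irr}$ on $\overline{\cM}_{1,1}$, familiar from the genus one recursion in Gromov--Witten theory \cite{getzler}. We use neither ECH nor the toric model in the proof, except through \eqref{eq:known}.

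\begin{definition}\label{def:domain}
A \defn{star-shaped domain} is a compact $X\subset\bR^4$ whose boundary $Y$ is smooth and transverse to the radial vector field. The standard Liouville form restricts to a contact form $\lambda$ on $Y$. Reeb orbits may be multiply covered. Their Conley--Zehnder index $\CZ$ is taken in a global trivialization of $\xi=\ker\lambda$, and is extended lower semicontinuously to degenerate orbits. We say:
\begin{enumerate}[(a)]
\item $X$ is \defn{dynamically convex} if every Reeb orbit has $\CZ\ge3$.
\item A \defn{Hopf orbit} is an embedded unknotted orbit with self-linking number $\slk=-1$. The least action of a Hopf orbit is $\AH(X)$.
\end{enumerate}
\end{definition}

\begin{definition}\label{def:capacities}
Let $Z(r)=\{\pi|z_1|^2<r\}\subset\bC^2$. The \defn{cylindrical capacity} $c_Z(X)$ is the infimum of $r$ such that $X$ embeds symplectically in $Z(r)$. Its \defn{stabilization} $\cst(X)$ is the infimum of $r$ such that $X\times\bR^{2N}$ embeds symplectically in $Z(r)\times\bR^{2N}$ for some $N$. We write $e(X)$ for Hofer's displacement energy, $\cSH(X)$ for the symplectic homology capacity, and $\cGH(X)$ for the first capacity of \cite{gh}. The last two may be taken over any field.
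\end{definition}

\begin{remark}
We do not prove that the shortest orbit of a dynamically convex domain is a Hopf orbit; Corollary \ref{cor:systole} reduces this to a question about $\cSH$. We also make no claim about the elementary capacity of \cite{elementary}, whose definition allows curves of any genus.
\end{remark}

\section{Preliminaries}\label{section:prelim}

\subsection{Review of holomorphic curves}\label{section:curves}

Let $X$ be a star-shaped domain with $\lambda$ non-degenerate. The Liouville flow identifies $\bR^4$ with $\hX=X\cup([0,\infty)\times Y)$, and $\omega=d(e^s\lambda)$ on the end. Fix a closed ball $B\subset\Int X$ centered at the origin. An $\omega$-compatible $J$ on $\hX$ is \defn{admissible} if it is standard on $B$ and agrees on the end with an $\bR$-invariant structure $J_Y$ on $\bR\times Y$ that preserves $\xi$ and sends $\partial_s$ to the Reeb vector field.

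\topic{Curves.} A \defn{curve} in $\hX$ or $\bR\times Y$ is a non-constant holomorphic map from a connected closed Riemann surface with finitely many punctures, asymptotic to a Reeb orbit at each puncture, up to reparametrization. Every curve has a positive puncture and covers a simple curve. The \defn{action} $\cA(u)$ is the total action of the positive ends. A curve in $\bR\times Y$ with no negative punctures becomes a curve in $\hX$ after translation.

A curve of genus $g$ with $n$ punctures has Fredholm index
\begin{equation}\label{eq:index}
\ind(u)=2g-2+n+\sum\CZ(\gamma_i^+)-\sum\CZ(\gamma_j^-).
\end{equation}
We use the compactness theorem of \cite{behwz}: curves with fixed genus, asymptotic orbits and number of marked points subconverge to a stable holomorphic building. A constant component of a building is called a \defn{ghost}. We also recall that, for degenerate orbits as well,
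\begin{equation}\label{eq:iterate}
\CZ(\gamma)\ge3\quad\Longrightarrow\quad\CZ(\gamma^q)\ge2q+1,
\end{equation}
because $\CZ(\gamma)\ge3$ means that the rotation number of $\gamma$ exceeds $1$.

\topic{Genericity.} We call $J$ \defn{generic} if the following hold.
\begin{enumerate}[(G1)]
\item Every simple curve in $\bR\times Y$ other than a trivial cylinder is regular. It therefore has $\ind\ge1$.
\item Every simple curve in $\hX$ that meets $\Int X$ is regular. Among these curves, those with a critical point, a non-transverse double point or a triple point are covered by countably many smooth maps from manifolds of dimension $\ind-2$.
\end{enumerate}
Property (G1) holds for generic $J_Y$ \cite{dragnev}. Property (G2) holds after a further generic perturbation in $\Int X\setminus B$, by the usual jet transversality argument \cite[Chapter 2]{wendlbook}. The special points need not lie in the perturbed region. Indeed, each curve in (G2) has an injective point in that region, and a cokernel element vanishing near that point vanishes everywhere by unique continuation.

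A point of $\Int X$ is \defn{generic} if it is a regular value of the evaluation maps on all the manifolds in (G2) with a marked point added, and is not a double point of a simple curve of index $2$. Almost every point is generic.

\topic{Asymptotic coefficients.} Call a puncture of a curve in $\hX$ \defn{even} if its orbit has even $\CZ$. At such a puncture, the largest negative eigenvalue $\mu$ of the asymptotic operator is simple. Its eigenfunction $f$ has winding number $\CZ/2$, and all smaller eigenvalues have smaller winding number. After a choice of asymptotic marker, the end is the graph over the trivial cylinder of a function
\[ e^{\mu s}\big(b\,f(t)+o(1)\big),\qquad b\in\bR. \]
The coefficient $b$ is a smooth function on the moduli space. Its derivative along a variation $\eta$ is the corresponding coefficient of $\eta$ (see \cite{siefring} and \cite[\S3]{ht}). Our moduli spaces include asymptotic markers, which only replaces them by finite covers.

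\topic{The normal operator.} Deformations of an immersed curve $u$ are governed by a Cauchy--Riemann operator $D$ of index $\ind(u)$ on its normal bundle $N$. The next lemma is a standard form of automatic transversality.

\begin{lem}\label{lem:automatic}
Let $u$ be an immersed genus zero curve in $\hX$ with $h$ even punctures and $\ind(u)=2k+h$, where $k\ge1$. Then $D$ is surjective. For any distinct points $z_1,\dots,z_k$ of the domain, evaluation and the asymptotic coefficients give an isomorphism
\[ \ker D\longrightarrow N_{z_1}\oplus\dots\oplus N_{z_k}\oplus\bR^h. \]
The same holds for any Cauchy--Riemann operator on $N$ with non-degenerate asymptotic operators of the same indices.
\end{lem}

\begin{proof}
By \cite{wendl}, the zeros of a non-zero $\eta\in\ker D$ are positive, and their count $Z$ satisfies
\[ Z+Z_\infty=\tfrac12(\ind(u)-2+h)=k-1+h. \]
Here $Z_\infty$ is the sum over the punctures of the non-negative amounts by which the winding of $\eta$ falls short of its largest possible value. If $\eta$ were sent to zero, we would have $Z\ge k$ and $Z_\infty\ge h$. So the map is injective. Since $\dim\ker D\ge 2k+h$, both assertions follow.
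\end{proof}

\topic{Adjunction.} If $u$ is a plane in $\hX$ asymptotic to an embedded orbit $\gamma$, the relative adjunction formula \cite[\S3]{bn} reads
\begin{equation}\label{eq:adjunction}
2\delta(u)=\slk(\gamma)+1.
\end{equation}
The count of singularities $\delta(u)$ is non-negative, and vanishes exactly when $u$ is embedded.

\subsection{The discriminant}\label{section:discriminant}

Let $\Sigma$ be a Riemann surface of genus one, $p\in\Sigma$, and $v\in T_p\Sigma$ a non-zero vector. There is a unique holomorphic $1$-form taking the value $1$ on $v$. Let $g_2$ and $g_3$ be the Weierstrass invariants of its period lattice. They extend continuously to the irreducible nodal curve of arithmetic genus one and are never both zero. Multiplying $v$ by $t>0$ multiplies them by $t^4$ and $t^6$. So each ray $\ell\subset T_p\Sigma$ contains a unique $v$ with $|g_2|^3+|g_3|^2=1$. Using this $v$, put
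\[ \Delta(\Sigma,p,\ell)=g_2^3-27g_3^2\in\bC. \]
The function $\Delta$ is continuous and vanishes exactly at the nodal curve. For the lattice $\bZ+\tau\bZ$ and $q=e^{2\pi i\tau}$ we have $g_2^3-27g_3^2=(2\pi)^{12}q\prod(1-q^n)^{24}$. Hence, if the node is opened with plumbing parameter $\epsilon\in\bC$, then
\begin{equation}\label{eq:simplezero}
\Delta=\epsilon\cdot(\text{a continuous nowhere vanishing function}).
\end{equation}

\section{Proof of the main theorem}\label{section:main}

Let $X$, $L$ and $J$ be as in Theorem \ref{thm:main}. Only finitely many orbits have action at most $L$, so there is a least action $a\le L$ of a genus zero curve in $\hX$. Among genus zero curves of action $a$, choose $u_0$ with the least number $n$ of punctures. Let $\cM$ be the moduli space of genus zero curves with the same asymptotic orbits as $u_0$. Every member of $\cM$ is simple, since a curve covered by it would have genus zero and smaller action.

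\subsection{Compactness}\label{section:compactness}

\begin{lem}\label{lem:compact}
Let $u_j\in\cM$ have marked points whose images converge in $\hX$. Then a subsequence converges, together with its marked points, to a member of $\cM$.
\end{lem}

\begin{proof}
The limit building has a non-constant component $v$ in $\hX$. It has genus zero and $\cA(v)\le a$, so $\cA(v)=a$. Therefore $v$ is the only non-constant component in $\hX$. Moreover, the upper levels have zero $d\lambda$-energy, so they consist of covers of trivial cylinders and ghosts.

The building has arithmetic genus zero. So each connected piece of the union of the upper levels is attached to $v$ at exactly one puncture. Each piece carries at least one of the $n$ positive ends. By the minimality of $n$, it carries exactly one, and is thus a chain of unbranched cylinders. There is only one marked point, so stability excludes these cylinders and all ghosts.
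\end{proof}

\begin{lem}\label{lem:interior}
Some immersed member of $\cM$ meets $\Int X$.
\end{lem}

\begin{proof}
If $u_0$ misses $\Int X$, it is a curve in $\bR\times Y$, and we may translate it so that it touches $\{0\}\times Y$ from above. It is regular by (G1), and $-\partial_s$ lies in the kernel of its linearized operator. So $\cM$ is a manifold near this curve, and a path in $\cM$ with velocity $-\partial_s$ enters $\Int X$. By (G2), the immersed curves are dense among those meeting $\Int X$.
\end{proof}

\subsection{The minimal curve is a plane}\label{section:plane}

Let $h$ be the number of even punctures of $u_0$. Odd punctures have $\CZ\ge3$ and even ones have $\CZ\ge4$. By \eqref{eq:index}, $\ind(u_0)-h$ is even and at least $4n-2$, so
\[ \ind(u_0)=2k+h\quad\text{with }k\ge1. \]
By Lemmas \ref{lem:interior} and \ref{lem:automatic}, the immersed members of $\cM$ cover a non-empty open subset of $\Int X$. Fix a generic point $x$ in this subset. Let $\cM_x$ be the space of curves in $\cM$ with a marked point mapping to $x$. By Lemma \ref{lem:compact}, it is a non-empty closed manifold of dimension $\ind(u_0)-2$.

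\begin{prop}\label{prop:plane}
The curve $u_0$ is a plane, and its asymptotic orbit $\gamma$ is embedded with $\CZ(\gamma)=3$.
\end{prop}

\begin{proof}
Let $T$ be the product of $\bR^h$ with the space of ordered $(k-1)$-tuples of distinct points in $\hX\setminus\{x\}$. It is a connected manifold of dimension $4(k-1)+h$. Let $\cM'$ be the space of members of $\cM_x$ with $k-1$ further marked points, whose images are distinct from one another and from $x$. The asymptotic coefficients and evaluation define a map
\[ F:\cM'\longrightarrow T \]
between manifolds of equal dimension. It is proper because $\cM_x$ is compact. By Lemma \ref{lem:automatic}, it is a local diffeomorphism at each immersed curve.

The ends of the curves in $\cM_x$ are uniformly close to trivial cylinders, so the non-immersed curves form a closed subset of $\cM'$. Let $S\subset T$ be its image. Then $S$ is closed, and by (G2) it is covered by countably many smooth images of manifolds of dimension $\dim T-2$. Thus $T\setminus S$ is connected and dense. The set $F(\cM')\setminus S$ is non-empty, open and closed in $T\setminus S$. Since $F(\cM')$ is closed, $F$ is surjective.

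On the other hand, the asymptotic coefficients are bounded on the compact space $\cM_x$, so $h=0$. Outside a compact subset of $\hX$, all curves in $\cM_x$ stay close to finitely many trivial cylinders. They therefore miss some point of $\hX$, and so $k=1$. Hence $\ind(u_0)=2$, which by \eqref{eq:index} forces $n=1$ and $\CZ(\gamma)=3$. The orbit is embedded by \eqref{eq:iterate}.
\end{proof}

It follows that $\cM_x$ is a finite set of planes. Since $x$ is generic, each of them is immersed, its only singularities are transverse double points, and $x$ is not one of these.

\subsection{Degenerations of genus one curves}\label{section:genusone}

\begin{lem}\label{lem:top}
Let $v$ be a non-trivial curve in $\bR\times Y$ whose only positive end is at $\gamma$. If $v$ has genus $g$ and $m$ negative ends, then $m\le g$.
\end{lem}

\begin{proof}
The curve is simple because $\gamma$ is embedded. Its negative ends have action less than $L$, hence $\CZ\ge3$. By (G1) and \eqref{eq:index},
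\[ 1\le\ind(v)\le(2g-1+m)+3-3m=2(g-m)+2.\qedhere \]
\end{proof}

Let $\cN$ be the moduli space of genus one curves in $\hX$ with one puncture, asymptotic to $\gamma$, and one marked point mapping to $x$. These curves are simple and have index $4$, so $\cN$ is a smooth surface.

Given $u\in\cM_x$ and a double point $u(z_1)=u(z_2)$, we may identify $z_1$ with $z_2$. The result is a stable map of arithmetic genus one. Let $\cN_0$ be the finite set of stable maps obtained in this way, and put $\overline\cN=\cN\cup\cN_0$, with the Gromov topology.

\begin{prop}\label{prop:genusone}
The space $\overline\cN$ is compact.
\end{prop}

\begin{proof}
Let a sequence $u_j\in\cN$ converge to a building. Its level in $\hX$ has a non-constant component $u$ passing through $x$.

\step{1.} We show that the upper levels contain only trivial cylinders over $\gamma$ and ghosts. Otherwise, let $v$ be the highest component that is neither. Its only positive end is at $\gamma$, and it is the only non-constant component in its level. It has a negative end, since the building reaches $\hX$. By Lemma \ref{lem:top}, $v$ has genus one and exactly one negative end. Then $u$ has genus zero, and $\cA(u)$ is at most the action of that end, which is less than $a$. This contradicts the choice of $a$.

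Consequently $u$ is the only non-constant component in $\hX$, and it is asymptotic to $\gamma$. If $u$ has genus one, stability shows that the building is just $u\in\cN$. So assume that $u$ is a plane. Then $u\in\cM_x$, and every non-constant component of the building is immersed.

\step{2.} We show that no connected union of ghosts of arithmetic genus one is attached at a single point $z$ of a non-constant component $w$. (This is a special case of the phenomenon in \cite{zinger}.) Choose a small disk $U$ about $z$ on which $w$ is an embedding. Near $w(z)$, choose a projection $\pi$ to a disk whose fibers are $J$-holomorphic and transverse to $w(U)$.

For large $j$, the part $U_j$ of the domain of $u_j$ that corresponds to $U$ and the ghosts has genus one. The map $\pi\circ u_j|_{U_j}$ has degree one over a fixed small disk $D'$ about $\pi(w(z))$. (If $w$ lies in an upper level, we first translate $u_j$.) By positivity of intersections, $u_j|_{U_j}$ meets each fiber over $D'$ exactly once, and transversely. So the preimage of $D'$ in $U_j$ is a disk. But this preimage contains the part of $U_j$ that converges to the ghosts, which has genus one. This is a contradiction.

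\step{3.} The trivial cylinder over $\gamma$ is embedded. So the genus of the building must come from joining two points $z_1\ne z_2$ of the plane $u$ with $u(z_1)=u(z_2)$, either directly or through ghost spheres. A stable ghost sphere would have to carry the marked point, making $x$ a double point of $u$. Hence there are no ghosts, and by stability no upper levels. The building lies in $\cN_0$.
\end{proof}

\subsection{Absence of double points}\label{section:nodes}

Since $\CZ(\gamma)$ is odd, the asymptotic operator of $\gamma$ can be joined to a complex-linear one through non-degenerate operators. Fix such a path. Deforming linearized operators to complex-linear ones, with this path at the puncture, orients $\cM_x$, $\cN$ and $\cN_0$; see \cite{bm}.

We use the standard theorem on gluing an interior node, in the following form. Suppose $\nu\in\cN_0$ is regular as a nodal curve. Then a neighborhood of $\nu$ in $\overline\cN$ is homeomorphic to a disk in $\bC$, with the plumbing parameter $\epsilon$ of the domain as a coordinate. The orientation of $\cN$ is the complex orientation of this disk multiplied by the sign of $\nu$. See \cite[Chapter 10]{ms} and, for arbitrary genus, \cite[Appendix B]{pardon}. The construction is local at the node and is not affected by the puncture.

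\begin{lem}\label{lem:signs}
Every $\nu\in\cN_0$ is regular and has sign $+1$.
\end{lem}

\begin{proof}
Let $\nu$ come from $u\in\cM_x$ and the double point $u(z_1)=u(z_2)$. The nodal curves are cut out of $\cM_x\times\bC\times\bC$ by requiring the two evaluation maps to agree. The double point is transverse, so $\nu$ is regular. Its sign is the sign of $u$ times the intersection sign of the two branches. The latter is $+1$.

The sign of $u$ is computed by deforming the normal operator, restricted to sections that vanish at the marked point, to a complex-linear operator. By Lemma \ref{lem:automatic} with $k=1$ and $h=0$, every operator in this deformation is invertible. So this sign is also $+1$.
\end{proof}

\begin{prop}\label{prop:embedded}
Every plane in $\hX$ asymptotic to $\gamma$ is embedded, and $\slk(\gamma)=-1$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:genusone}, Lemma \ref{lem:signs} and gluing, $\overline\cN$ is a closed oriented topological surface, possibly empty or disconnected. Near each point of $\cN_0$, the parameter $\epsilon$ is a positively oriented coordinate.

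Fix a point $y_0$ on $\gamma$. Let a member of $\overline\cN$ have domain $\Sigma$ and puncture $p$. Since $\gamma$ is embedded, there is exactly one ray $\ell\subset T_p\Sigma$ along which the $Y$-component of the curve converges to $y_0$. This ray depends continuously on the curve. So \S\ref{section:discriminant} gives a continuous function
\[ \Delta:\overline\cN\longrightarrow\bC \]
whose zero set is $\cN_0$. By \eqref{eq:simplezero}, it has local degree $+1$ at each zero. A map from a closed oriented surface to $\bC$ has degree zero. Hence $\cN_0$ is empty.

Thus the planes in the non-empty set $\cM_x$ are embedded. By \eqref{eq:adjunction}, $\slk(\gamma)=-1$, and by \eqref{eq:adjunction} again, every plane asymptotic to $\gamma$ is embedded.
\end{proof}

\subsection{The asymptotic orbit}\label{section:hopf}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It remains to show that $\gamma$ is unknotted; the argument is of the kind used in \cite{hwz}. Let $\cP$ be the space of planes in $\cM$ with one marked point. The evaluation map $\cP\to\hX$ is a local diffeomorphism by Proposition \ref{prop:embedded} and Lemma \ref{lem:automatic}, and it is proper by Lemma \ref{lem:compact}. Since $\hX$ is simply connected, it maps each component of $\cP$ diffeomorphically onto $\hX$. In particular, distinct planes in one component of $\cM$ are disjoint.

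Choose $y\in Y\setminus\gamma$ and planes through $(s_j,y)$ with $s_j\to\infty$. Their limit building has a non-trivial component in $\bR\times Y$. By Lemma \ref{lem:top}, the highest such component is a plane $v$ asymptotic to $\gamma$. Its high translates form a connected family in $\cM$. So $v$ is embedded and disjoint from all its other translates. The vector field $\partial_s$ gives a non-zero element of the kernel of the normal operator of $v$, and this element has no zeros by Lemma \ref{lem:automatic}. The projection of $v$ to $Y$ is therefore an injective immersion.

For large $s_0$, the part of $v$ in $\{s\le s_0\}$ projects to an embedded disk whose boundary is $C^1$-close to $\gamma$. Hence $\gamma$ is unknotted.
\end{proof}

\section{Capacities of dynamically convex domains}\label{section:capacities}

In \S\S\ref{section:compactdomain}--\ref{section:stable}, $X$ is any star-shaped domain, possibly degenerate, and $L>0$ satisfies:
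\begin{equation}\label{eq:hyp}
\text{every orbit of action at most $L$ has $\CZ\ge3$ and is not a Hopf orbit.}
\end{equation}

\subsection{Curves in a compact domain}\label{section:compactdomain}

\begin{prop}\label{prop:area}
There are a non-degenerate star-shaped domain $X'\subset\Int X$ and a compatible $J'$ on $X'$, standard near $0$ and cylindrical near $\partial X'$, with the following property. Every non-constant proper $J'$-holomorphic map from a connected genus zero Riemann surface to $\Int X'$ that passes through $0$ has area greater than $L$.
\end{prop}

\begin{proof}
\step{1.} Approximate $X$ from the inside, in $C^\infty$, by non-degenerate domains $X_j$. A sequence of orbits $\gamma_j$ of $\partial X_j$ of action at most $L$ subconverges to an orbit $\gamma$ of $\partial X$, and $\CZ(\gamma)\le\liminf\CZ(\gamma_j)$. So for large $j$, all orbits of $\partial X_j$ of action at most $L$ have $\CZ\ge3$.

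Suppose the $\gamma_j$ were Hopf orbits with $\CZ=3$. Then $\gamma$ would be embedded by \eqref{eq:iterate}. It would therefore be transversely isotopic to $\gamma_j$ for large $j$, contradicting \eqref{eq:hyp}. Put $X'=X_j$ for some large $j$, and choose a generic admissible $J$ on its completion. By Theorem \ref{thm:main}, there is no genus zero $J$-holomorphic curve of action at most $L$.

\step{2.} Let $X'_R=X'\cup([0,R]\times\partial X')$. Rescaling identifies $(X'_R,e^{-R}\omega)$ with $(X',\omega)$. We claim that the image $J'$ of $J$ has the required property for large $R$.

If not, there are $R_j\to\infty$ and proper genus zero $J$-holomorphic maps $u_j$ to $\Int X'_{R_j}$, passing through $0$, of area at most $e^{R_j}L$. The integral of $\lambda$ over $u_j^{-1}(\{s=\rho\})$ is non-decreasing in $\rho$. By Stokes' theorem it is at most $L$, and the area of $u_j$ in $X'_\rho$ is at most $e^\rho L$.

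The compactness theorem of \cite{fh} applies to sequences whose area and genus are bounded on each set of a compact exhaustion. It yields a non-constant proper $J$-holomorphic map $v$ from a connected genus zero surface $\Sigma$ to the completion. Again, $\lambda$ has integral at most $L$ over each regular level of $s\circ v$.

\step{3.} We check that $v$ is a curve in the sense of \S\ref{section:curves}. Measure area on the end with $ds\wedge\lambda+d\lambda$. The area of $v$ in $\{\rho\le s\le\rho+2\}$ is then at most $3L$. By the maximum principle, each component of $v^{-1}(\{s>\rho\})$ reaches $\{s=\rho+1\}$. By monotonicity, it contributes to this area at least a positive constant independent of $\rho$. So $\Sigma$ has finitely many ends.

Next, the Dirichlet energy of $s\circ v$ on $\{0\le s\le\rho\}$ equals the integral of $ds\wedge\lambda$ there, which is at most $L\rho=o(\rho^2)$. So $\Sigma$ is parabolic, and hence is a sphere with finitely many punctures. Since $v$ has finite Hofer energy, it is asymptotic to Reeb orbits of total action at most $L$ \cite{hwz1}. This contradicts Step 1.
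\end{proof}

\subsection{Symplectic homology}\label{section:sh}

The following way of extracting a holomorphic curve from Floer theory goes back to Hermann \cite{hermann}; for the equivariant case, compare \cite{zhou}.

\begin{prop}\label{prop:gh}
Under \eqref{eq:hyp}, $\cGH(X)\ge L$.
\end{prop}

\begin{proof}
Let $X'$ and $J'$ be as in Proposition \ref{prop:area}. By monotonicity, it suffices to rule out $\cGH(X')<L$. By definition \cite{gh}, this inequality says that $[X']\otimes[\mathrm{pt}]$ lies in the image of the connecting map
\[ SH^{S^1,+,L'}_*(X')\longrightarrow H_*(X',\partial X')\otimes H_*(BS^1) \]
for some $L'<L$, which we may assume is not a period.

Compute this map with Hamiltonians $H_\epsilon$ of slope $L'$ at infinity, converging to some $H_0$ as $\epsilon\to0$. On $X'$, take $H_\epsilon=\epsilon h$, where $h$ is a fixed negative function. We require that $0$ be the only critical point of $h$, and that $h=|z|^2+\mathrm{const}$ on a ball $B'$ about $0$ on which $J'$ is standard. The almost complex structures may be taken equal to $J'$ on $X'$, because every trajectory that has to be made transverse leaves $X'$. We choose them to converge as $\epsilon\to0$.

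The minimum $0$ of $H_\epsilon$ represents $[X']$. So for each small $\epsilon$ there is a parametrized Floer trajectory $u_\epsilon:\bR\times S^1\to\bR^4$, of energy at most $L$, that joins $0$ to a non-constant orbit. Use coordinates $(\sigma,t)$ in which the action increases with $\sigma$, so that $u_\epsilon\to0$ as $\sigma\to-\infty$. Translate so that $\sigma=0$ is the first time the loop $u_\epsilon(\sigma,\cdot)$ meets $\partial B'$.

For $\sigma\le0$ the equation reads $\partial_\sigma u_\epsilon+i\partial_tu_\epsilon=-2\epsilon u_\epsilon$. The mean $m(\sigma)$ of the loop thus satisfies $m'=-2\epsilon m$. Since $m\to0$ as $\sigma\to-\infty$, the mean vanishes for all $\sigma\le0$.

There is no bubbling because $\omega$ is exact. So a subsequence converges in $C^\infty_{loc}$ to a solution $u$ for $H_0$ of energy at most $L$, and $u$ is $J'$-holomorphic on $u^{-1}(X')$. For $\sigma\le0$, the loops $u(\sigma,\cdot)$ lie in $B'$ and have mean zero, and $u(0,\cdot)$ meets $\partial B'$. Hence $u$ is non-constant and extends holomorphically over $\sigma=-\infty$ with value $0$.

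Let $K\subset\Int X'$ be compact. If $u^{-1}(K)$ were not compact in the extended domain, then by finiteness of the energy some loops $u(\sigma_j,\cdot)$ with $\sigma_j\to+\infty$ would converge to a constant loop in $K$. Their actions would tend to $0$, which is the action at $\sigma=-\infty$. Then $u$ would have zero energy, which is false.

So the component of $u^{-1}(\Int X')$ containing the point $\sigma=-\infty$ is mapped properly to $\Int X'$. It has genus zero and area at most $L$, contradicting Proposition \ref{prop:area}.
\end{proof}

\subsection{Stabilization}\label{section:stable}

\begin{prop}\label{prop:stable}
Under \eqref{eq:hyp}, $\cst(X)\ge L$.
\end{prop}

\begin{proof}
Suppose $\varphi$ embeds $X\times\bR^{2N}$ in $Z(r)\times\bR^{2N}$, with $r<r'<L$. Extend $J'$ to a compatible structure on $X$, and let $Q\subset\bC^N$ be a large closed ball about $0$. We may regard $\varphi(X\times Q)$ as a subset of $S^2\times T^{2N+2}$, where the sphere has area $r'$ and the torus is large. Extend $\varphi_*(J'\oplus i)$ to a compatible structure on this manifold. By \cite{gromov}, there is a holomorphic sphere of area $r'$ through $\varphi(0,0)$.

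Let $\Sigma$ be the component, containing the point mapped to $\varphi(0,0)$, of the preimage of $\varphi(\Int X'\times\Int Q)$. Since $X'\subset\Int X$, monotonicity in $X\times\bC^N$ bounds the diameter of the image of $\Sigma$ in terms of $J'$ and $L$ alone. So for large $Q$, this image stays away from $X'\times\partial Q$, and its projection to $\Int X'$ is a proper $J'$-holomorphic map.

If the projection were constant, $\Sigma$ would be the whole sphere, which exactness forbids. So it is non-constant, has genus zero, passes through $0$, and has area at most $r'$. This contradicts Proposition \ref{prop:area}.
\end{proof}

\subsection{Equality of the capacities}

\begin{proof}[Proof of Theorem \ref{thm:capacities}]
If $X$ is dynamically convex, then \eqref{eq:hyp} holds for every $L<\AH(X)$. By Propositions \ref{prop:gh} and \ref{prop:stable}, both $\cGH(X)$ and $\cst(X)$ are at least $\AH(X)$. Clearly $\cst(X)\le c_Z(X)$. The theorem now follows from \eqref{eq:known} and \eqref{eq:chain}.
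\end{proof}

Let $A_{\min}(X)$ be the least action of a Reeb orbit. A convex domain whose boundary has positive curvature is dynamically convex \cite{hwz} and satisfies $\cSH=A_{\min}$ \cite{ak,irie}. So we obtain the following, whose second assertion is due to \cite{aek}.

\begin{cor}\label{cor:systole}
A dynamically convex domain $X$ has a Hopf orbit of action $A_{\min}(X)$ if and only if $\cSH(X)=A_{\min}(X)$. In particular, if $X$ is convex and its boundary has positive curvature, then $c_Z(X)=A_{\min}(X)$.
\end{cor}

\end{document}
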